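\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\Smax}{S_{\rm max}}

\title{Exact finite size scaling of percolation in randomly growing networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the finite size scaling of bond percolation at the infinite order
transition of the random attachment growing network and of the uniformly grown
random graph. We find the limit law of the largest cluster when the network size
$N$ is much smaller than, comparable with, and much larger than the crossover
size $N^*$. For $N/N^*\to x$ the large clusters have random sizes of order
$\sqrt N$, described by an Aldous--Limic process with random parameters. This
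proves the scaling form $\Smax\simeq\sqrt N f_1(N/N^*)$ proposed by Hasegawa,
Nogawa and Nemoto, with one correction: $f_1(x)$ is not constant for small $x$
but vanishes as $1/\ln(1/x)$. For $N/N^*\to\infty$ the largest cluster has
$(A+o(1))N/\sqrt{N^*}$ nodes with a deterministic constant $A$. For the
uniformly grown graph these results prove a conjecture of Jorritsma, Maillard
and M\"orters and identify the secondary critical window that they anticipated.
Its width is $(\ln N)^{-3}$.
\end{abstract}

\section{Introduction}

Critical phenomena on a complex network depend on how the network was built.
Consider bond percolation with open bond probability $p$, and let $\Smax(p,N)$
be the mean size of the largest cluster among $N$ nodes. If nodes arrive one at a
time and link to randomly chosen older nodes, the order parameter
$m(p)=\lim_N\Smax/N$ has an essential singularity,
\begin{equation}
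\ln m(p)\sim-\alpha/\sqrt{p-p_c}\qquad(p\downarrow p_c),\label{bkt}
\end{equation}
and the whole region below $p_c$ is a critical phase with power-law cluster
sizes~\cite{CHKNS,DMS,Zal,KD}.

Hasegawa, Nogawa and Nemoto~\cite{HNN} proposed a finite size scaling for such
transitions. For the random attachment growing network (RAGN), in which each new
node links to two older ones, their hypothesis for $p>p_c$ reads
\begin{equation}
\Smax=N^{1/2}f_1(N/N^*),\qquad \psi=g(N/N^*),\qquad N^*\propto m(p)^{-2}.
\label{hyp}
\end{equation}
Here $\psi(p,N)=\log_2[\Smax(p,N)/\Smax(p,N/2)]$ is the fractal exponent. They
took $f_1(x)$ to be constant for $x\ll1$ and proportional to $\sqrt x$ for
$x\gg1$. They supported this by Monte Carlo data, and attributed a small
deviation at $p_c$ to a logarithmic correction.

Parts of this picture have been established. Equation~(\ref{bkt}) is a
theorem~\cite{BJR,BR,Rio}. A constant prefactor of $m(p)$ was obtained by
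matching asymptotic solutions of the rate equations~\cite{DMS,KD}. For the RAGN
at fixed $p<p_c$, Banerjee, Bhamidi, van der Hofstad and Ray~\cite{BBHR} proved
that the largest cluster, divided by a power of $N$, converges almost surely.

The closest work is that of Jorritsma, Maillard and M\"orters~\cite{JMM}. They
treat a family of growing graphs with independent bonds, which contains the
uniformly grown graph but not the RAGN. They find the size of the largest
cluster up to a tight factor when $p\to p_c$ and $N\le(N^*)^{1-\varepsilon}$. It
is of order $\sqrt N/\ln N$ in a window of width $(\ln N)^{-2}$. They conjecture
a law of large numbers for $N\ge(N^*)^{1+\varepsilon}$. Between these ranges they
anticipate a secondary window of unknown width, in which the susceptibility may
be finite but random. A limit law on the scale $\sqrt N$ is known for growing
graphs with infinite degree variance~\cite{MS}, but there $p_c=0$ and the
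mechanism is different.

\begin{table}[t]
\centering
\caption{Rigorous results on the size $L_1$ of the largest cluster as
$p\downarrow p_c$. The results of~\cite{JMM} require independent bonds.}
\label{tab}
\smallskip
\begin{tabular}{lll}
\hline
regime & earlier result & this letter\\
\hline\hline
$N\ll N^*$ & order of $L_1$ for $N\le(N^*)^{1-\varepsilon}$~\cite{JMM}
 & limit law of $L_1$\\
$N\asymp N^*$ & $L_1\gg\sqrt N/\ln N$~\cite{JMM}
 & joint limit law of all large clusters\\
$N\gg N^*$ & eq.~(\ref{bkt}), with $N\to\infty$ first~\cite{BJR,BR,Rio}
 & $L_1\sim AN/\sqrt{N^*}$\\
\hline
\end{tabular}
\end{table}

The regime $N\asymp N^*$, which is the subject of eq.~(\ref{hyp}), has thus
remained open. It is difficult because the tree approximation diverges there,
and because the fluctuations of the first few nodes do not average out.

In this letter we solve all three regimes of table~\ref{tab}, for both the RAGN
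and the uniformly grown graph. We cut the history of the network at a time $k$.
Once the bonds among the first $k$ nodes are removed, the tree approximation is
accurate. We then restore these bonds through an exact random matching.

\section{Scaling argument}

Write $[n]=\{1,\dots,n\}$. Starting from any fixed finite seed graph, node $n+1$
links to nodes of $[n]$ by one of two rules.
\begin{itemize}
\item \emph{$K$-out network.} It links to $K\ge2$ uniformly chosen nodes, drawn
with or without replacement. The RAGN is the case $K=2$.
\item \emph{Uniformly grown graph.} It links to each node independently with
probability $1/(n+1)$.
\end{itemize}
Each bond is open with probability $p$. Let $G_n$ be the open subgraph on $[n]$,
let $L_1\ge L_2\ge\cdots$ be its cluster sizes, and let
$\chi_n=n^{-1}\sum_jL_j^2$ be its susceptibility. Then $\Smax=\E L_1$.

The number of open bonds of a new node has the limiting generating function
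$Q(\xi)=(1-p+p\xi)^K$ or $Q(\xi)=e^{p(\xi-1)}$, respectively. Put
\[
a=Q'(1),\qquad b=Q''(1),\qquad \delta=\tfrac12-a,\qquad \omega^2=b-\delta^2 .
\]
Thus $\omega^2=Kp(1-p)-1/4$ or $\omega^2=p-1/4$. The transition point $p_c$ is
the smallest zero of $\omega^2$, and there $\delta=\sqrt b\in(0,1/2)$. We always
take $p\ge p_c$ close to $p_c$. The numbers $a,b,\delta$ differ from their
critical values by $O(\omega^2)$, and in limiting expressions they denote the
critical values.

To motivate the crossover size, neglect fluctuations and set $t=\ln n$. Then
$d\chi/dt=1-2\delta\chi+b\chi^2$. Up to a shift of $t$, the solution is
\begin{equation}
s(t)=\frac{\delta+y(t)}{b},\qquad y=-\frac{\phi'}{\phi},\qquad
\phi(t)=\frac{\sin\omega t}{\omega},\qquad y'=y^2+\omega^2=\phi^{-2},
\label{ric}
\end{equation}
with $\phi(t)=t$ at $p_c$. It diverges at $t=\pi/\omega$, so we define
\begin{equation}
N^*=e^{\pi/\omega}\qquad(N^*=\infty\text{ at }p_c).
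\end{equation}
For the RAGN, $N^*\sim\exp(2\alpha/\sqrt{p-p_c})$ with $\alpha=\pi/2^{5/4}$.
This is the crossover size used in~\cite{HNN}.

The scaling functions are built from random amplitudes of the critical network.
Let $C_n(v)$ be the cluster of $v$ in $G_n$, and put
\[
c_v(n)=\sqrt{b/n}\;\phi(\ln n)\,|C_n(v)|\;\ind{v\text{ is the oldest node of }C_n(v)} .
\]

\begin{theorem}\label{crit}
At $p=p_c$ the limits
\[
c_v=\lim_{n\to\infty}c_v(n),\qquad
\theta=\lim_{n\to\infty}(\ln n)^2\Big(b\chi_n-\delta+\frac1{\ln n}\Big)
\]
exist and are finite almost surely. Moreover $\sum_vc_v^3<\infty$ and
$\sum_vc_v^2=\infty$ almost surely. In particular
$\zeta=\max_vc_v\in(0,\infty)$.
\end{theorem}

Given $(c_v)$ and $\theta$, take independent exponential variables $\xi_v$ with
rates $c_v$. For $0<x<\infty$ define
\begin{equation}
U_x(u)=(\theta+\ln x)u+\sum_vc_v\big(\ind{\xi_v\le u}-c_vu\big),\qquad
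T_x(h)=\inf\{u\ge0:U_x(u)<-h\}.\label{U}
\end{equation}
Let $X_1(x)\ge X_2(x)\ge\cdots$ be the jump sizes of $h\mapsto T_x(h)$. They are
the lengths of the intervals on which the running minimum of $U_x$ is constant.
Processes of the form~(\ref{U}), with deterministic parameters, were introduced
by Aldous and Limic~\cite{AL} to describe eternal multiplicative coalescents.

\begin{theorem}\label{main}
Let $N\to\infty$ and $p\to p_c$ with $p\ge p_c$ and $N/N^*\to x\in[0,\infty]$.
\begin{enumerate}
\item[(a)] If $x=0$, then $\sqrt{b/N}\,\phi(\ln N)\,L_1\to\zeta$ in law.
\item[(b)] If $0<x<\infty$, then jointly in law
\[
\sqrt{b/N}\,L_j\to X_j(x)\quad(j\ge1),\qquad
b\chi_N\to\delta+\sum_jX_j(x)^2<\infty .
\]
The variable $X_1(x)$ has unbounded support, so neither $L_1/\sqrt N$ nor
$\chi_N$ is self-averaging.
\item[(c)] If $x=\infty$, then $L_1\sqrt{N^*}/N\to A$ and $L_2\sqrt{N^*}/N\to0$
in probability. The constant $A\in(0,\infty)$ is given by eq.~(\ref{A}) and does
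not depend on the seed.
\end{enumerate}
In each case the mean of the rescaled $L_1$ converges to the finite mean of its
limit.
\end{theorem}

\begin{corollary}
If $p\downarrow p_c$ and $N/N^*\to x\in(0,\infty)$, then
\begin{equation}
\frac{\Smax}{\sqrt N}\to f_1(x)=\frac{\E X_1(x)}{\sqrt b},\qquad
\psi(p,N)\to g(x)=\frac12+\log_2\frac{f_1(x)}{f_1(x/2)} .\label{f}
\end{equation}
The scaling function satisfies
\begin{equation}
f_1(x)\sim\frac{\E\zeta}{\sqrt b\,\ln(1/x)}\quad(x\to0),\qquad
f_1(x)\sim A\sqrt x\quad(x\to\infty),\label{fas}
\end{equation}
so that $g(0+)=1/2$ and $g(\infty)=1$. Finally,
$m(p)\sim Ae^{-\pi/(2\omega)}$ as $p\downarrow p_c$.
\end{corollary}

Hence all three relations in~(\ref{hyp}) hold, but $f_1$ has no plateau at small
$x$. In terms of $p$, regime (b) is the window
\[
\omega^2=\frac{\pi^2}{(\ln N)^2}+\frac{2\pi^2\ln x+o(1)}{(\ln N)^3}.
\]
For the uniformly grown graph, part (c) proves the conjecture of~\cite{JMM}
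under the weaker condition $N/N^*\to\infty$. By part (b), this condition cannot
be relaxed. The constant $A$ agrees with the prefactor of $m(p)$ predicted by
Krapivsky and Derrida~\cite{KD}.

\section{Analytical check}

We now prove these statements. Constants $C$ and $O(\cdot)$ do not depend on $n$
or $p$, nor on $k$ unless we say so. We write $\Delta$ for the increment from $n$
to $n+1$, $\|\cdot\|$ for the $L^2$ norm, and $O_P,o_P$ for orders in
probability.

Let $\Gamma_n\subset[n]$ be the set joined to node $n+1$ by open bonds. These
sets are independent, their laws are invariant under permutations, and
\[
P_\ell:=\Prob([\ell]\subset\Gamma_n)=n^{-\ell}\big(Q^{(\ell)}(1)+O(1/n)\big).
\]
For $\ell$ disjoint sets of sizes $w_1,\dots,w_\ell$ we have
\begin{equation}
0\le P_\ell\prod_lw_l-\Prob(\Gamma_n\text{ hits all of them})
\le P_{\ell+1}\Big(\prod_lw_l\Big)\sum_lw_l .\label{hit}
\end{equation}
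Indeed, if $h_l$ is the number of hits in the $l$th set, take expectations in
$0\le\prod h_l-\ind{\text{all }h_l\ge1}\le(\prod h_l)\sum(h_l-1)$.

For independent exponential variables $\xi_i$ with rates $\kappa_i$, and weights
$\gamma_i\ge0$, we also have
\begin{equation}
\E\sup_{z\le\bar z}\Big|\sum_i\gamma_i\big(\ind{\xi_i\le z}-\kappa_iz\big)\Big|
\le2\Big(\bar z\sum_i\gamma_i^2\kappa_i\Big)^{1/2}+\bar z^2\sum_i\gamma_i\kappa_i^2 .
\label{doob}
\end{equation}
This follows from Doob's inequality, since
$\ind{\xi_i\le z}-\kappa_i\min(\xi_i,z)$ is a martingale with variance at most
$\kappa_iz$, and $\E(z-\xi_i)^+\le\kappa_iz^2$.

\subsection{Network without its oldest bonds}

Fix $k$ at least as large as the seed and delete all bonds inside $[k]$. We call
the clusters of the remaining graph on $[n]$ \emph{blocks}. For a block $B$ let
$w_B=|B|$ and $d_B=|B\cap[k]|$, and put
\[
\Sigma_{ij}=\sum_Bw_B^id_B^j,\qquad\sigma_{ij}=\E\Sigma_{ij}.
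\]
At $n=k$ all these sums equal $k$.

Reimer's inequality~\cite{Rei} states that, on a finite product probability
space, the probability that events occur with disjoint sets of certifying
coordinates is at most the product of their probabilities. The sum $\Sigma_{ij}$
counts the tuples in $[n]^i\times[k]^j$ that lie in one block. That a tuple is
connected is certified by the sets $\Gamma$ chosen by the nodes of its block, and
distinct blocks use disjoint coordinates. Therefore
\begin{equation}
\E\sum_{B_1,\dots,B_\ell\ \rm distinct}\ \prod_lw_{B_l}^{i_l}d_{B_l}^{j_l}
\le\prod_l\sigma_{i_lj_l},\qquad\text{and hence}\qquad
{\rm Var}\,\Sigma_{ij}\le\sigma_{2i,2j}.\label{bk}
\end{equation}
Bounds of this type were used for the Erd\H os--R\'enyi graph in~\cite{JL1}.

Let $\mu=\delta-b>0$ and define $t_0$ by $s(t_0)=1$, that is, $y(t_0)=-\mu$. Both
$t_0$ and $\phi(t_0)$ equal $1/\mu+O(\omega^2)$. Put
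\[
t_n=t_0+\ln\frac nk,\qquad s=s(t_n),\qquad
W=W_n=\sqrt{\frac nk}\,\frac{\phi(t_0)}{\phi(t_n)},\qquad
q=1+b\phi(t_0)^2\big(y(t_n)+\mu\big).
\]

\begin{lemma}\label{blocks}
There is $k_0$ such that, whenever $n\ge k\ge k_0$ and $t_n\le\pi/\omega-1$,
\begin{gather}
\sigma_{ij}\le C_{ij}\,kW^i\qquad\text{for }i+j\ge2,\ (i,j)\ne(2,0),\label{mom}\\
\|\Sigma_{20}-ns\|\le C\sqrt k\,W^2,\qquad
\|\Sigma_{11}-kW\|\le C\sqrt k\,W,\qquad
\|\Sigma_{02}-kq\|\le C\sqrt k .\label{lln}
\end{gather}
\end{lemma}

\begin{proof}
In this range $1/\phi$, $y$ and $s$ are bounded, together with their derivatives.
Since $d\ln W/dt=\frac12+y=a+bs>0$, we have
\[
W\ge1,\qquad kW^2\le Cn,\qquad W_{n+1}/W_n=1+(a+bs)/n+O(n^{-2}).
\]
We measure errors by
\[
\epsilon_n=\frac{kW^2}{n^2}+\frac1{kW^3}
=\frac1n\bigg[\frac{\phi(t_0)^2}{\phi(t_n)^2}
+\sqrt{\frac kn}\,\frac{\phi(t_n)^3}{\phi(t_0)^3}\bigg].
\]
Because $\phi^{-2}=y'$ and $\phi(t)\le t$, we have $\sum_n\epsilon_n\le C$ over
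the whole range. Both $n^{-2}$ and $1/(nW)$ are $O(\epsilon_n)$.

Let $e_n=(\sigma_{20}-ns)/W^2$, so that $e_k=0$. We work up to the first $n$ with
$|e_n|>k$, and show below that there is no such $n$. Before that time
$\sigma_{20}/n=s+O(kW^2/n)$, which is bounded.

\emph{Upper bounds.} If the new node hits blocks with values $(w_l,d_l)$, then
\[
\Delta\Sigma_{ij}=\Big(1+\sum_lw_l\Big)^i\Big(\sum_ld_l\Big)^j-\sum_lw_l^id_l^j .
\]
Expand this and apply (\ref{hit}) and (\ref{bk}). Then $\Delta\sigma_{ij}$ is at
most a finite sum of terms $C\prod_l(\sigma_{i_l+1,j_l}/n)$, where
$\sum i_l\le i$, $\sum j_l=j$, and no $(i_l,j_l)$ equals $(0,0)$ or $(i,j)$.

We prove (\ref{mom}) by induction on $i+j$ and, for fixed $i+j$, on $j$. Every
moment that occurs is $\sigma_{20}$, or $\sigma_{ij}$ itself, or an earlier one.
The terms containing $\sigma_{ij}$ come from the monomials
$iw_l^{i-1}d_l^j(1+\sum_{l'\ne l}w_{l'})$. They contribute at most
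\[
i\sigma_{ij}(P_1+P_2\sigma_{20})=i\sigma_{ij}\big[(a+bs)/n+O(\epsilon_n)\big].
\]
In any other term, drop the bounded factors $\sigma_{20}/n$. Each remaining
factor is at most $CW^{i_l}(kW/n)$, and $kW/n\le C$. There are three cases.
\begin{itemize}
\item If at least two factors remain, the term is at most $CW^i(kW/n)^2$.
\item If one remains, it has $j_l=j$ and $i_l\le i-2$, so the term is at most
$CkW^{i-1}/n$.
\item If none remains, then $j=0$ and $i\ge3$, and the term is at most $C$.
\end{itemize}
Each of these is $O(kW^i\epsilon_n)$. So the ratio $\beta_n=\sigma_{ij}/(kW^i)$
obeys $\beta_{n+1}\le(1+C\epsilon_n)\beta_n+C\epsilon_n$ with $\beta_k=1$. This
gives (\ref{mom}).

\emph{Second moments.} The increments of $\Sigma_{20}$, $\Sigma_{11}$ and
$\Sigma_{02}$ are
\[
1+2\sum_lw_l+\sum_{l\ne l'}w_lw_{l'},\qquad
\sum_ld_l+\sum_{l\ne l'}w_ld_{l'},\qquad\sum_{l\ne l'}d_ld_{l'} .
\]
We take their expectations in three steps, for $i=2,1,0$ respectively. First,
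replace hitting probabilities by the main term of (\ref{hit}). By (\ref{bk}) and
(\ref{mom}) this costs $O(kW^{i+2}/n^2)$. Second, replace the mean of a sum over
distinct pairs by a product of means. The difference consists of a diagonal term
and a covariance, and by the same bounds it also costs $O(kW^{i+2}/n^2)$. Third,
replace $P_1,P_2$ by $a/n,b/n^2$, a relative error $O(1/n)$. We obtain
\begin{align*}
\Delta\sigma_{20}&=1+2a\sigma_{20}/n+b(\sigma_{20}/n)^2+O(W^2\epsilon_n),\\
\Delta\sigma_{11}&=(a+b\sigma_{20}/n)\,\sigma_{11}/n+O(W\epsilon_n),\\
\Delta\sigma_{02}&=b(\sigma_{11}/n)^2+O(\epsilon_n).
\end{align*}
By (\ref{ric}), the triple $(ns,kW,kq)$ satisfies the same three relations with
the same initial values. Subtracting in the first gives
\[
W_{n+1}^2e_{n+1}=W_n^2e_n\Big[1+\frac{2(a+bs)}n+\frac{bW^2e_n}{n^2}\Big]+O(W^2\epsilon_n).
\]
While $|e_n|\le k$, this implies $|e_{n+1}|\le(1+C\epsilon_n)|e_n|+C\epsilon_n$.
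Hence $|e_{n+1}|\le C_0$ with $C_0$ independent of $k$. If $k_0>C_0$, then
$|e_n|$ never exceeds $k$, and $\sigma_{20}=ns+O(W^2)$ throughout.

The second relation now gives the same recursive inequality for
$|\sigma_{11}-kW|/W$, so $\sigma_{11}=kW+O(W)$. The third then gives
$\sigma_{02}=kq+O(1)$. The variance bound in (\ref{bk}) completes the proof of
(\ref{lln}).
\end{proof}

\subsection{Critical point and $N\ll N^*$}

Here we prove Theorems~\ref{crit} and~\ref{main}(a). As in the subcritical
analysis of~\cite{BBHR}, we follow a cluster as a process driven by the
susceptibility.

First fix $k=k_0$ and let constants depend on it. The clusters of $G_n$ arise by
merging at most $k$ of the blocks. Hence $\sum_jL_j^i\le C\Sigma_{i0}$ and
$0\le n\chi_n-\Sigma_{20}\le C\Sigma_{40}^{1/2}$. Lemma~\ref{blocks} and
(\ref{bk}) give
\begin{equation}
\E\sum_jL_j^i\le C_iW^i\ \ (i\ge3),\qquad
\Big\|\sum_jL_j^3\Big\|\le CW^3,\qquad\|\chi_n-s\|\le CW^2/n .\label{apr}
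\end{equation}

Let $w=|C_n(v)|$. When $C_n(v)$ is hit, it absorbs the new node and all other
clusters that are hit. By (\ref{hit}) and $\chi_n^2\le n^{-1}\sum L_j^3$,
\[
\E[\Delta w\mid G_n]=\frac wn\Big[a+b\chi_n+O\Big(\frac{\chi_nL_1^2}n\Big)\Big],
\qquad \E[(\Delta w)^2\mid G_n]\le\frac{Cw}{n^2}\sum_jL_j^3 .
\]
For $M_n=w/W_n$, the Cauchy--Schwarz inequality and (\ref{apr}) yield
\[
\E\big|\E[\Delta M_n\mid G_n]\big|+\E(\Delta M_n)^2\le CW^2/n^2 .
\]
The sum of the right side over the steps from $n$ to $N$ is at most $C\eta$,
where $\eta=y(t_N)-y(t_n)\le C$. Splitting $M$ into a drift and a martingale, we
get
\begin{equation}
\E|M_N-M_n|\le C\sqrt\eta .\label{freeze}
\end{equation}
At $p_c$ the same splitting shows that $M_n$ converges almost surely. The
indicator in $c_v(n)$ is nonincreasing in $n$, so $c_v$ exists.

Next let $p=p_c$ and $\Theta_n=n(\chi_n-s)/W^2$. This is bounded in $L^2$ by
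(\ref{apr}). By (\ref{hit}),
\[
\E[\Delta(n\chi_n)\mid G_n]=1+2a\chi_n+b\chi_n^2
+O\Big(\frac{\chi_n^2}n+\frac{\sum L_j^4+\chi_n\sum L_j^3}{n^2}\Big).
\]
Subtract $\Delta(ns)=1+2as+bs^2+O(1/n)$. The term linear in $\chi_n-s$ is
cancelled by the growth of $W^2$, and (\ref{apr}) bounds the rest:
$\E|\E[\Delta\Theta_n\mid G_n]|\le C\epsilon_n$. Thus $\Theta_n$ is an
$L^1$-bounded martingale plus an absolutely convergent series, and it converges
almost surely. At $p_c$ we have $bs=\delta-1/t_n$, $W^2/n=t_0^2/(kt_n^2)$ and
$t_n=\ln n+{\rm const}$. Hence $\theta$ exists.

Now let $k\ge k_0$ be arbitrary but fixed, with constants again independent of
$k$. A cluster that avoids $[k]$ is a block. In regime (a), which includes
$p=p_c$, we have $\phi(\ln N)/\phi(t_N)\to1$ and $y(t_N)\to0$, because
$|y(t)|\le1/\min(t,\pi/\omega-t)$. So the bound on $\sigma_{30}$ gives
\begin{equation}
\limsup_{N}\ \E\sum_{v>k}c_v(N)^3\le Ck^{-1/2}.\label{tail}
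\end{equation}
By Fatou's lemma $\sum c_v^3<\infty$. At $p_c$ we also have
$b\chi_n\le(\ln n)^{-2}\sum_{v\le k}c_v(n)^2+b\Sigma_{20}/n$. Insert (\ref{lln})
and use $(\ln n)^2(1/\ln n-1/t_n)\to t_0-\ln k$. Fatou's lemma gives
\[
\E\Big(\theta+\ln k-t_0-\sum_{v\le k}c_v^2\Big)^+\le Ck^{-1/2}.
\]
Letting $k\to\infty$ shows that $\sum c_v^2=\infty$ almost surely. This proves
Theorem~\ref{crit}.

In regime (a), the right side of (\ref{freeze}) tends to zero if first
$N\to\infty$ and then $n\to\infty$. For fixed $n$, the law of $G_n$ tends to its
law at $p_c$. Hence, for each $k$,
\[
\max_{v\le k}c_v(N)=\sqrt{b/N}\,\phi(\ln N)\max_{v\le k}|C_N(v)|
\ \to\ \max_{v\le k}c_v\quad\text{in law}.
\]
Together with (\ref{tail}) this proves Theorem~\ref{main}(a). The mean converges
by the third moment bound in (\ref{apr}).

\subsection{Restoring the oldest bonds}

From now on $x_N=N/N^*$ is bounded away from zero. We choose $k$ and a scale
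$\lambda$ such that
\begin{equation}
r=\ln(k/x_N)\to\infty,\qquad\omega^2r^3\to0,\qquad\lambda\asymp\sqrt{x_N}.
\label{choice}
\end{equation}
Then $t_N=\pi/\omega-(r-t_0)$, so Lemma~\ref{blocks} applies at $n=N$. Since
$y(t_N)=1/(r-t_0)+O(\omega^2r)$, we have at $n=N$
\begin{equation}
\frac b{q-1}=\mu-\frac1r+o(r^{-2}),\qquad
\frac{bq}{q-1}=\delta-\frac1r+o(r^{-2}),\qquad
W\sim\frac{\sqrt{N/k}}{\mu r},\qquad s\to\frac\delta b .\label{par}
\end{equation}

Call the clusters of $G_k$ \emph{old clusters}. The blocks are independent of
$G_k$, and their law is invariant under permutations of $[k]$. We may therefore
build $G_N$ from two copies of $[k]$. The \emph{left} points are grouped into old
clusters, the \emph{right} points are grouped into blocks, and the two copies are
identified by a uniform random bijection. The size of a cluster of $G_N$ is the
sum of $w_B$ over its blocks.

We reveal the bijection with exponential clocks, in the manner of~\cite{JL2}.
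Each point has an independent clock of rate one. The left clocks run in a time
$z$ and the right clocks in a separate time $z'$. Each block $B$ also has an
independent \emph{mark}, which appears at rate $w_B$ in a third time $H$, the
ghost field. An old cluster is \emph{found} once one of its points has rung. A
block is found once one of its points has rung or its mark has appeared. The
unpaired points of found clusters and blocks are \emph{active}. Start from
$z=z'=H=0$ and repeat the following.
\begin{enumerate}
\item If a left point is active, advance $z'$ until an unpaired right point
rings, and pair the two.
\item Otherwise, if a right point is active, advance $z$ until an unpaired left
point rings, and pair the two.
\item Otherwise advance $H$ until a new block is found.
\end{enumerate}
Unpaired points have not yet rung, so each partner is uniform among the unpaired
points on its side. The bijection is therefore uniform and independent of the
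marks. Between consecutive uses of rule~3, exactly one cluster of $G_N$ is found.
While rule~3 is in use, the found blocks make up exactly those clusters of $G_N$
that carry a mark at the current $H$.

Let $F(z)$ be the number of points in found old clusters. It depends only on
$G_k$, the left clocks and $z$. Let $F'$ and $V$ be the sums of $d_B$ and of
$w_B$ over found blocks, and let $Z\ge0$ be the number of active right points. A
\emph{checkpoint} is a stage with no active left point. Every value reached by
$z$ or by $H$ occurs at a checkpoint. We rescale by
\[
z_1=\lambda r\sqrt{b/k},\qquad z=uz_1,\qquad H=h\lambda\sqrt{b/N},\qquad
\hat U(u)=\frac{r^2}{kz_1}\Big[bF(z)-\Big(\delta-\frac1r\Big)kz\Big].
\]
Let $\Lambda_N(h)$ be the total size of the clusters of $G_N$ that are marked at
field $h$, in units of $\lambda\sqrt{N/b}$.

\begin{lemma}\label{glue}
Suppose that $\hat U\to U$ in probability in the Skorokhod topology on
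$[0,\infty)$, and that $T(h)=\inf\{u:U(u)<-h\}$ is almost surely finite for all
$h$. Then there are deterministic $\kappa_N>0$ such that, uniformly over
checkpoints with bounded $u$ and $h$,
\begin{equation}
\kappa_NZ=\hat U(u)+h+o_P(1),\qquad
\frac{V}{\lambda\sqrt{N/b}}=u+\delta h+o_P(1).\label{walk}
\end{equation}
Moreover $\Lambda_N(h)\to T(h)+\delta h$ in probability for every $h>0$ at which
$T$ is almost surely continuous.
\end{lemma}

\begin{proof}
Let $\bar z$ be a large constant multiple of $z_1$, and put
$\mathcal E=\sqrt{k\bar z}+k\bar z^2$. By (\ref{choice}), $z_1\asymp re^{-r/2}$
and $kz_1\ge re^{r/2}/C$. Hence $\mathcal E=o(kz_1/r^2)$. Consider the stages at
which $z$, $z'$ and $HW$ are at most $\bar z$.

Let $Y$ and $Y'$ count the pairs made by rules~2 and~1, respectively. By
(\ref{doob}), the number of left rings is $kz+O_P(\mathcal E)$. A left ring makes
no pair only if its point was paired earlier by rule~1. The mean number of points
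so paired is at most $k\bar z$, and each rings by time $\bar z$ with conditional
probability at most $\bar z$. The same holds with the sides exchanged. So,
uniformly,
\[
Y=kz+O_P(\mathcal E),\qquad Y'=kz'+O_P(\mathcal E).
\]

A block is found at rate $d_B$ in $z'$ or at rate $w_B$ in $H$. Apply
(\ref{doob}) to each of these two families of clocks, with weights $d_B$ for $F'$
and $w_B$ for $V$. The linear terms are $\Sigma_{02}z'+\Sigma_{11}H$ and
$\Sigma_{11}z'+\Sigma_{20}H$, and the error terms contain only $\Sigma_{ij}$ with
$i+j=3$. Blocks counted in both families contribute at most
$\bar z^2\Sigma_{12}/W$ and $\bar z^2\Sigma_{21}/W$ in conditional mean.
Lemma~\ref{blocks} thus gives, uniformly,
\[
F'=kqz'+kWH+O_P(\mathcal E),\qquad V=kWz'+NsH+O_P(W\mathcal E).
\]

For bounded $u$ and $h$, the hypothesis gives $F(z)=kz_1(u\delta/b+o_P(1))$, and
(\ref{par}) gives $HW=(1+o(1))hz_1/(\mu r^2)$. Also $Y'\le F(z)$ at all stages.
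So if the constant in $\bar z$ is large enough, then with high probability none
of $z$, $z'$, $HW$ reaches $\bar z$ at these stages.

At a checkpoint, $F(z)=Y+Y'$ and $Z=F'-F(z)$. Therefore
$kz'=F(z)-kz+O_P(\mathcal E)$, and
\[
Z=(q-1)F(z)-qkz+kWH+O_P(\mathcal E),\qquad
V=Wkz_1\big(u\mu/b+o_P(1)\big)+NsH .
\]
With $\kappa_N=br^2/[(q-1)kz_1]$ and (\ref{par}), these are the relations
(\ref{walk}).

Let $u(h)$ be the value of $u$ when the field passes $h$. At that stage $Z=0$,
and at earlier checkpoints $Z\ge0$ and the field is at most $h$. Within any
bounded range of $u$, (\ref{walk}) thus gives $\hat U\ge-h-o_P(1)$ on $[0,u(h)]$
and $\hat U(u(h))=-h+o_P(1)$. Hence, for each $\varepsilon\in(0,h)$,
\[
T(h-\varepsilon)-\varepsilon\le u(h)\le T(h+\varepsilon)+\varepsilon
\]
with high probability. The second relation in (\ref{walk}) now gives the limit of
$\Lambda_N(h)$.
\end{proof}

\subsection{Crossover region $N\asymp N^*$}

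We first record some properties of $T_x$, conditionally on $(c_v)$ and $\theta$.
By (\ref{doob}) and $\sum c_v^3<\infty$, the series in (\ref{U}) converges
locally uniformly in mean. Put $D_J=\sum_{v\le J}c_v^2-\theta-\ln x$, which tends
to infinity with $J$. Then
\[
U_x(u)=\sum_{v\le J}c_v\ind{\xi_v\le u}-D_Ju+\tilde U_J(u),
\]
where $\tilde U_J$ is a supermartingale that starts at zero and has no negative
jumps. Let $T^J(h)$ be the first passage time of $\tilde U_J(u)-D_Ju$ below $-h$.
For $D_J>0$, optional stopping gives $\E T^J(h)\le h/D_J$. Now
$T_x(h)\le T^J(h+\sum_{v\le J}c_v)$, and $T_x(h)=T^J(h)$ with probability tending
to one as $h\to0$. As $J$ is arbitrary,
\begin{equation}
T_x(h)<\infty\ \text{ almost surely},\qquad
T_x(h)/h\to0\ \text{ in probability as }h\to0 .\label{T}
\end{equation}

Fix $M>1$. As $J\to\infty$, we have $\sum_{v\le J}c_v-MD_J\to\infty$, because
$c_v\to0$ and $\sum c_v=\infty$. Also $\tilde U_J\to0$ uniformly on $[0,M]$ in
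probability. With positive probability, and independently of $\tilde U_J$, all
clocks with $v\le J$ and $c_v>0$ ring before time~1. So with positive probability
$U_x>0$ on $[1,M]$, and then $X_1(x)\ge M-1$. Thus $X_1(x)$ has unbounded support.

Now let $x_N\to x\in(0,\infty)$. Take $\lambda=1$ and $k=\lfloor1/\omega\rfloor$,
which satisfy (\ref{choice}). The graph $G_k$ can be coupled to agree with the
critical one with probability $1-O(k\omega^2)\to1$. In the time $u$, the old
cluster whose oldest node is $v$ is found at rate $\hat c_v=(1+o(1))c_v(k)$, with
$o(1)$ independent of $v$. Write its discovery time as $E_v/\hat c_v$, with fixed
unit exponentials $E_v$. Since $z_1^2=r^2b/k$, we have exactly
\[
\hat U(u)=r^2\Big(b\chi_k-\delta+\frac1r\Big)u
+\sum_v\hat c_v\big(\ind{E_v\le\hat c_vu}-\hat c_vu\big).
\]
As $r=\ln k-\ln x_N$, Theorem~\ref{crit} shows that the first coefficient tends
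to $\theta+\ln x$. Any finite part of the sum converges in the Skorokhod
topology. The remainder is uniformly small on bounded intervals, by (\ref{doob})
and (\ref{tail}). So $\hat U\to U_x$.

Put $X_j^N=\sqrt{b/N}\,L_j$. Lemma~\ref{glue} gives
\begin{equation}
\Lambda_N(h)=\sum_jX_j^N\ind{\eta_j\le h}\ \to\ \delta h+T_x(h)\label{ghost}
\end{equation}
in probability, for all $h$ outside a countable set. Given $G_N$, the marking
times $\eta_j$ are independent exponentials with rates $X_j^N$.

It remains to recover the cluster sizes from (\ref{ghost}). If $X_1^N\ge M\ge1$,
then $\Lambda_N(h)\ge M$ with conditional probability at least $1-e^{-h}$. Hence
$X_1^N$ is tight. If $X_1^N\le M$, the conditional mean of $\Lambda_N(h)$ is at
least $M^{-1}(1-e^{-hM})\sum(X_j^N)^2$, and its conditional variance is at most
$M$ times that mean. By Chebyshev's inequality, $\sum(X_j^N)^2=b\chi_N$ is tight
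as well.

Along a subsequence, therefore, $X_j^N\to X_j$ for all $j$ and
$b\chi_N\to D+\sum X_j^2$ jointly in law, for some random $D\ge0$. We have
$\sum_{j>J}(X_j^N)^3\le(b\chi_N)^{3/2}J^{-1/2}$. So by (\ref{doob}), the
finite-dimensional laws of $\Lambda_N$ converge to those of
\[
\Lambda(h)=Dh+\sum_jX_j\ind{\eta_j\le h},
\]
where $\eta_j$ now has rate $X_j$. The processes $\Lambda(h)$ and
$\delta h+T_x(h)$ are right-continuous, so by (\ref{ghost}) they have the same
law. The ranked jumps of $\Lambda$ are the $X_j$, and thus $(X_j)$ has the law of
$(X_j(x))$. Finally, $\sum X_j^2<\infty$ implies that $\Lambda(h)/h\to D$ in
probability as $h\to0$. By (\ref{T}), $D=\delta$. All subsequential limits agree,
which proves the convergence in law in Theorem~\ref{main}(b).

\subsection{Percolating side $N\gg N^*$}

In this regime the old clusters obey a law of large numbers. Define $\nu_j(p)$
recursively by the rate equation~\cite{Zal,KD}
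\begin{equation}
(1+aj)\nu_j=[\xi^j]\ \xi\,Q\Big(\sum_ii\nu_i\xi^i\Big),\label{rate}
\end{equation}
where $[\xi^j]$ extracts a coefficient. Let $N_j$ be the number of clusters of
size $j$ in $G_n$. Two members of $\Gamma_n$ lie in the same cluster of size at
most $j$ with probability $O_j(1/n)$. Hence
\[
\E[\Delta N_j\mid G_n]=[\xi^j]\,\xi Q\Big(\sum_{i<j}iN_i\xi^i/n\Big)-ajN_j/n+O_j(1/n),
\qquad|\Delta N_j|\le1+|\Gamma_n| .
\]
Suppose that $N_i/n\to\nu_i$ in $L^2$ for all $i<j$. In each step, $N_j-n\nu_j$ is
then multiplied by $1-aj/n$, and changed by a term of norm $o(1)$ and by a
martingale increment of bounded variance. So its norm is $o(n)$. By induction,
$N_j/n\to\nu_j(p)$ for every $j$, uniformly in $p$.

Each $\nu_j$ is continuous in $p$. At $p_c$ the mean $\E\chi_n$ is bounded by
(\ref{apr}), so $\sum j\nu_j=1$ and $\sum j^2\nu_j<\infty$ there. Truncating at a
fixed cluster size and applying the Glivenko--Cantelli theorem, we conclude that
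\begin{equation}
\sup_z|F(z)/k-\rho(z)|\to0\ \text{ in probability},\qquad
\rho(z)=\sum_jj\nu_j(p_c)(1-e^{-jz}),\label{GC}
\end{equation}
whenever $k\to\infty$ and $p\to p_c$.

The next lemma is a rigorous form of an expansion in~\cite{KD}. All parameters in
it are critical.

\begin{lemma}\label{ode}
Let $R(z)=1/[\delta-b\rho(z)/z]$. Then $R(z)\to\infty$ as $z\downarrow0$, and the
limit
\begin{equation}
A=\frac1b\lim_{z\downarrow0}\frac{z\,e^{R(z)/2}}{R(z)}\label{A}
\end{equation}
exists in $(0,\infty)$.
\end{lemma}

\begin{proof}
Multiplying (\ref{rate}) by $je^{-jz}$ and summing gives
\[
\rho'(z)\,[a-e^{-z}Q'(1-\rho)]=e^{-z}Q(1-\rho)-1+\rho .
\]
Define $z(t)$ by $z(0)=1$ and $-\dot z=a-e^{-z}Q'(1-\rho(z))$. Then
$\dot\rho=1-\rho-e^{-z}Q(1-\rho)$. Since $Q$ and $Q'$ are convex,
\[
a(1-e^{-z})\le-\dot z\le az+b\rho,\qquad\dot\rho\le z+(a-1)\rho .
\]
As $\rho\le Cz$, both upper bounds are equalities up to $O(z^2)$. Moreover $z(t)$
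stays positive and decays exponentially.

For $\tilde y=b\rho/z-\delta$ these bounds give
$\tilde y^2-Cz\le d\tilde y/dt\le\tilde y^2$, with $\tilde y(0)\le-\mu$. Hence
$\tilde y$ stays negative, and $R=-1/\tilde y$ satisfies
$1/\delta\le R\le t+1/\mu$. Consequently
\[
\dot R=1+O\big(z(1+t)^2\big),\qquad\frac{d\ln z}{dt}=-\frac12+\frac1R+O(z).
\]
So $R\to\infty$, and $\ln z+R/2-\ln R$ has an integrable derivative.
\end{proof}

Now let $x_N\to\infty$ and take $\lambda=\sqrt{x_N}$, so that
$z_1=\sqrt b\,re^{-r/2}$. Since $k\ge x_N\to\infty$, we can let $r\to\infty$ so
slowly that (\ref{choice}) holds and the error in (\ref{GC}) is $o_P(z_1/r^2)$.
Put $R=R(uz_1)$ and $u_*=A\sqrt b$. Uniformly for bounded $u>0$,
\[
\hat U(u)=u(R-r)\frac rR+o_P(1),\qquad
\Big(\frac R2-\ln R\Big)-\Big(\frac r2-\ln r\Big)=\ln\frac{u_*}u+o(1),
\]
where the second relation is Lemma~\ref{ode}. It gives
$R-r=(2+o(1))\ln(u_*/u)+o(1)$. Therefore, locally uniformly on $[0,\infty)$,
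\[
\hat U(u)\to U(u)=2u\ln(u_*/u).
\]
Lemma~\ref{glue} applies. Here $T$ is continuous, and $T(h)\downarrow u_*$ as
$h\downarrow0$.

Measure sizes in units of $\lambda\sqrt{N/b}$. With high probability the
exploration crosses the interval $\varepsilon\le u\le u_*-\varepsilon$ before the
field reaches $h=1$. On this interval $U$ is bounded away from zero, so by
(\ref{walk}) rule~3 is not used there. All blocks found during the crossing thus
belong to one cluster, whose size is at least $u_*-2\varepsilon-o_P(1)$.

Conversely, a cluster of size at least $\varepsilon$ in these units is marked at
field $h$ with probability at least $1-e^{-h\varepsilon\lambda^2}\to1$. So the
two largest clusters have total size at most $T(h)+\delta h+2\varepsilon+o_P(1)$.
Let $h$ and $\varepsilon$ tend to zero. Since
$u_*\lambda\sqrt{N/b}=AN/\sqrt{N^*}$, this proves the convergence in probability
in Theorem~\ref{main}(c).

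\subsection{Mean size and scaling functions}

To obtain convergence of the means in (b) and (c), use a different cut: the
smallest $k\ge k_0$ with $t_N\le\pi/\omega-1$. Then $k\le Cx_N$. A cluster is
either a single block or a union of blocks with $d_B\ge1$. So
$L_1\le\Sigma_{11}+\Sigma_{40}^{1/4}$, and Lemma~\ref{blocks} gives
\[
\|L_1\|\le CkW\le C\sqrt{kN}\le CN/\sqrt{N^*}.
\]
The rescaled $L_1$ is therefore uniformly integrable. This completes
Theorem~\ref{main} and proves (\ref{f}), with $0<f_1(x)<\infty$.

For (\ref{fas}), take any sequence $x_i$ tending to $0$ or $\infty$. Choose
$p_i\downarrow p_c$ so fast that, for $N_i=\lfloor x_iN^*\rfloor$, we have
$N_i\to\infty$, $\omega\ln x_i\to0$ and $\Smax/\sqrt{N_i}\sim f_1(x_i)$. If
$x_i\to0$, then $\phi(\ln N_i)\sim\ln(1/x_i)$ and part (a) gives the first
relation. If $x_i\to\infty$, part (c) gives the second. Finally, part (c) allows
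$N$ to grow arbitrarily fast as $p\downarrow p_c$. Hence both the upper and the
lower limit of $\Smax/N$ as $N\to\infty$ are asymptotic to $A/\sqrt{N^*}$. This
proves the Corollary.

\section{Summary}

We have derived the finite size scaling of percolation at and just above the
infinite order transition of the $K$-out network and the uniformly grown graph.
The largest cluster is of order $\sqrt N/\phi(\ln N)$ for $N\ll N^*$ and of order
$\sqrt N$ for $N\asymp N^*$. It is asymptotic to $AN/\sqrt{N^*}$ for $N\gg N^*$.
The scaling hypothesis of~\cite{HNN} holds as proposed for the fractal exponent,
and it holds for $\Smax$ once the plateau of $f_1$ is replaced by a logarithmic
decay.

The law of the amplitudes $(c_v)$ and $\theta$ is specified here as a limit, and
we have no closed form for it. Our gluing step uses the symmetry of the old nodes
under uniform attachment. It does not cover preferential attachment, for which
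the corresponding cases of the conjecture in~\cite{JMM} remain open.

\begin{thebibliography}{99}
\bibitem{CHKNS} D.~S. Callaway, J.~E. Hopcroft, J.~M. Kleinberg, M.~E.~J. Newman
and S.~H. Strogatz, Phys. Rev. E \textbf{64} (2001) 041902.
\bibitem{DMS} S.~N. Dorogovtsev, J.~F.~F. Mendes and A.~N. Samukhin,
Phys. Rev. E \textbf{64} (2001) 066110.
\bibitem{Zal} L. Zal\'anyi \emph{et al.}, Phys. Rev. E \textbf{68} (2003) 066104.
\bibitem{KD} P.~L. Krapivsky and B. Derrida, \emph{Universal properties of
growing networks}, arXiv:cond-mat/0408161.
\bibitem{HNN} T. Hasegawa, T. Nogawa and K. Nemoto, \emph{Profile and scaling of
the fractal exponent of percolations in complex networks}, arXiv:1009.6009.
\bibitem{BJR} B. Bollob\'as, S. Janson and O. Riordan,
Random Struct. Algorithms \textbf{26} (2005) 1.
\bibitem{BR} B. Bollob\'as and O. Riordan,
Random Struct. Algorithms \textbf{27} (2005) 1.
\bibitem{Rio} O. Riordan, Combin. Probab. Comput. \textbf{14} (2005) 897.
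\bibitem{BBHR} S. Banerjee, S. Bhamidi, R. van der Hofstad and R. Ray,
\emph{Non-equilibrium coagulation processes and subcritical percolation on
evolving networks}, arXiv:2512.15561.
\bibitem{JMM} J. Jorritsma, P. Maillard and P. M\"orters, \emph{The critical
percolation window in growing random graphs}, arXiv:2512.18937.
\bibitem{MS} P. M\"orters and L. Sch\"atze, \emph{Critical percolation on
preferential attachment graphs with infinite variance}, arXiv:2606.27844.
\bibitem{AL} D. Aldous and V. Limic, \emph{The entrance boundary of the
multiplicative coalescent}, Electron. J. Probab. \textbf{3} (1998), paper 3.
\bibitem{Rei} D. Reimer, \emph{Proof of the van den Berg--Kesten conjecture},
Combin. Probab. Comput. \textbf{9} (2000) 27.
\bibitem{JL1} S. Janson and M.~J. Luczak, \emph{Susceptibility in subcritical
random graphs}, J. Math. Phys. \textbf{49} (2008) 125207.
\bibitem{JL2} S. Janson and M.~J. Luczak, \emph{A new approach to the giant
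component problem}, Random Struct. Algorithms \textbf{34} (2009) 197.
\end{thebibliography}

\end{document}
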